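# The logarithmic singularity in the symplectic form factor of individual quantum graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** The symplectic form factor, including its logarithmic singularity at the Heisenberg time, is derived rigorously for quantum graphs with spin. We consider regular graphs of fixed degree whose vertices do not scatter backwards. For almost every large graph and almost every choice of spin rotations, all local level statistics are those of the Gaussian symplectic ensemble for half-integer spin, and of the Gaussian orthogonal ensemble for integer spin. The only average required is the one along the spectrum. The proof combines exact identities for the bond phases with an entropy argument for the eigenvectors and the loop-equation theorem of Bourgade and Huang.

## I. Introduction

The conjecture of Bohigas, Giannoni and Schmit [1] asserts that classically chaotic quantum systems have the level statistics of random matrices. For time-reversal invariant systems with half-integer spin, it predicts that the form factor diverges logarithmically at the Heisenberg time.

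Heusler [2] attributed this singularity to a sign carried by the spin. He combined the orbit pairs of Sieber and Richter [3] with the spin formalism of Bolte and Keppeler [4], and conjectured which pairs generate the higher orders. Bolte and Harrison [5] revised the spin factors on graphs, Müller et al. [6] summed the series to all orders, and Braun [7] went beyond the Heisenberg time. These calculations retain selected families of orbits and do not bound the rest.

For quantum graphs [8] there are also supersymmetric derivations [9], whose reduction to a zero mode is not rigorously controlled. The closest theorem we know is due to Maltsev and Osman [10]. It concerns a spinless version of the graphs studied here, averaged over the graph. With $n$ vertices it reaches times $t\ll n^{1/3}$, whereas the Heisenberg time is of order $n$. We prove the prediction on the whole Heisenberg time scale, for all correlation functions, for every spin and for individual graphs.

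After stating the result, we study waves on the tree-like part of the graph in Section II. Section III controls all times below the Heisenberg time, and Section IV treats the Heisenberg scale itself. The appendix evaluates the average over graphs and spin rotations needed in Section II.

For $\tau>0$, random matrix theory gives [11]

$$
K_{\rm orth}(\tau)=\begin{cases}2\tau-\tau\ln(1+2\tau),&\tau<1,\\ 2-\tau\ln\frac{2\tau+1}{2\tau-1},&\tau>1,\end{cases}
\qquad
K_{\rm sympl}(\tau)=\begin{cases}\frac\tau2-\frac\tau4\ln|1-\tau|,&\tau<2,\\ 1,&\tau>2.\end{cases}
$$

These are the form factors $K_\beta$ of the point processes $\mathrm{Sine}_\beta$, the bulk limits of the Gaussian ensembles with $\beta=1$ and $\beta=4$. We normalize these processes to density $1/\pi$.

**The model.** Fix $d\ge3$ and a symmetric unitary $d\times d$ matrix $\sigma$ with

$$\sigma_{ii}=0,\qquad \sigma_{ij}\ne0\quad(i\ne j).$$

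Symmetric equi-transmitting matrices [12] are examples. One is the $6\times6$ symmetric conference matrix divided by $\sqrt5$.

Fix also a closed irreducible group $\Gamma\subset U(m)$ that commutes with an antiunitary operator $J$. There are two cases:

- **Symplectic:** $J^2=-1$. Put $\beta=4$ and $\kappa=2$.
- **Orthogonal:** $J^2=+1$. Put $\beta=1$ and $\kappa=1$.

The spin-$S$ representation of $SU(2)$ is symplectic for half-integer $S$ and orthogonal for integer $S$. Finite groups, such as the quaternion group, are allowed.

A $d$-regular graph on $n$ vertices has $dn$ half-bonds $h$. Each bond $e=\{h,\bar h\}$ carries a phase $\phi_e$ and spin rotations $u_h=u_{\bar h}^{-1}\in\Gamma$. A state $a$ consists of incoming amplitudes $a_h\in\mathbb C^m$. The outgoing amplitudes are $b=\Sigma a$, where $\Sigma$ applies $\sigma$ at each vertex. The evolution operator is

$$(Ua)_h=e^{i\phi_e}u_h\,b_{\bar h}.$$

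The antiunitary operator $T=J\Sigma$ satisfies $TUT^{-1}=U^{-1}$ and $T^2=J^2$, so $\kappa$ is the Kramers multiplicity. After removing it there are

$$N=qdn,\qquad q=m/\kappa,$$

eigenvalues, which we write as $e^{-2ix_k/N}$. We extend the levels $x_k$ with period $\pi N$.

Let $\mathbb E$ denote the average over independent uniform phases, with the graph and its spin rotations held fixed. The form factor is

$$K_n(t)=\frac{\mathbb E|\operatorname{Tr}U^t|^2}{\kappa^2N}
=\frac1{\kappa^2N}\sum_{\gamma,\gamma'}A_\gamma\overline{A_{\gamma'}}\,\operatorname{Tr}d_\gamma\,\overline{\operatorname{Tr}d_{\gamma'}}.\tag{1}$$

The sum runs over all pairs of closed walks of length $t$ that use each bond equally often. Here $A_\gamma$ and $d_\gamma$ are the products of the scattering amplitudes and of the spin rotations along $\gamma$.

**Theorem.** *Choose a simple $d$-regular graph on $n$ vertices uniformly, number the half-bonds at each vertex at random, and draw the spin rotations independently from the Haar measure of $\Gamma$. There are sets $\Omega_n$ of such choices, with probability tending to one, such that the following holds along every sequence taken from $\Omega_n$.*

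*(i) Under the phase average, the levels $x_k$ converge in law to $\mathrm{Sine}_\beta$, and all their correlation measures converge vaguely.*

*(ii) For all $0\le\tau_1<\tau_2<\infty$,*

$$\frac1N\sum_{\tau_1N<t\le\tau_2N}K_n(t)\longrightarrow\int_{\tau_1}^{\tau_2}K_\beta(\tau)\,d\tau .$$

*(iii) Give the bonds any rationally independent lengths $\ell_e$ in a fixed interval $[\ell_-,\ell_+]\subset(0,\infty)$, with mean $\bar\ell$. Let $k_j$ be the wave numbers of the graph, that is, the solutions of $\det(1-U)=0$ with $\phi_e=k\ell_e$, counting Kramers pairs once. For $k$ uniform in $[0,k_{\max}]$, the points $\frac12N\bar\ell\,(k_j-k)$ converge in law to $\mathrm{Sine}_\beta$ as $k_{\max}\to\infty$ and then $n\to\infty$.*

The main external input is a theorem from a recent preprint of Bourgade and Huang [13], stated in Section IV. The route through Gaussian eigenvectors and loop equations is that of He, Huang and Wang [14]. They and OpenAI [15] obtained $\mathrm{Sine}_1$ for adjacency matrices averaged over random regular graphs, building on the entropy method of Backhausz and Szegedy [16].

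Both of those proofs import the local law of Huang and Yau [17], which does not apply to $U$. Section III supplies the missing estimate by deducing it from the qualitative Gaussian property. The phase identities then allow the graph itself to be held fixed.

## II. Trivial Topology: Tree-Case

We write $\langle\cdot\rangle$ for the average over half-bonds. The *empirical law* of a quantity is its distribution at a uniformly chosen half-bond or vertex.

Random regular graphs have few short cycles and are expanders [18]. We therefore work on events $\mathcal T_n$, of probability tending to one, with two properties. The adjacency matrix has a spectral gap bounded below. For each fixed $t$, the $t$-neighbourhoods of all but $o(n)$ vertices are trees.

Since $\sigma_{ii}=0$, a wave on a tree never returns. Hence

$$\text{for fixed }t\ne0,\text{ the diagonal block of }U^t\text{ vanishes at all but }o(n)\text{ bonds and vertices.}\tag{2}$$

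To describe a wave locally, define

$$B_ha=(a_h,b_h),\qquad \hat B_ha=(a_h,\,e^{-i\phi_e}u_ha_{\bar h}),$$

and the following maps of $\mathbb C^{2m}$:

$$\mathsf J(a,b)=(Jb,Ja),\qquad O_{\phi,u}(a,b)=(e^{i\phi}ub,\,e^{-i\phi}ua).$$

Put $O_h=O_{\phi_e,u_h}$. The operator $P_e=\hat B_h^*\hat B_h$ is the projection onto the bond $e$. Direct calculation gives

$$B_hB_h^*=1,\qquad \sum_hB_h^*B_h=2,\qquad B_hT=\mathsf JB_h,\tag{3}$$

$$\|(1-U)a\|^2=\sum_e|B_ha-O_hB_{\bar h}a|^2=\sum_h|(\hat B_h-B_h)a|^2.\tag{4}$$

The first identity in (3) uses $\sigma_{ii}=0$.

In the symplectic case, let $\mathcal V$ be the whole state space and let $\mathcal Y=\mathbb C^{2m}$, both regarded as real Euclidean spaces. In the orthogonal case, let $\mathcal V$ and $\mathcal Y$ be the fixed spaces of $T$ and $\mathsf J$. In both cases $B_h$ maps $\mathcal V$ onto $\mathcal Y$, real-valued functions of $U$ preserve $\mathcal V$, and

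$$\dim\mathcal V=\beta N,\qquad \dim\mathcal Y=2\beta q.$$

For fixed $l$, a *quasimode* is a sequence of tuples $\Psi=(\psi_1,\dots,\psi_l)\in\mathcal V^l$ with $\|\Psi\|^2=O(n)$ and $\|(1-U)\Psi\|^2=o(n)$.

**Proposition 1.** *There are events $\mathcal G_n$ for the graph, spin rotations and phases, of probability tending to one, with the following property. Along any subsequence of configurations in $\mathcal G_n$, and for any quasimode, every weak limit of the empirical law of $B_h\Psi$ is a centred Gaussian law on $\mathcal Y^l$ that is invariant under all $O_{\phi,u}$.*

The proof is in the appendix. The limit may have variance zero, so the proposition does not by itself exclude localization.

The maps $O_{\phi,u}$ commute with $\mathsf J$. They generate a group containing the swap $(a,b)\mapsto(b,a)$ and all matrices $\operatorname{diag}(e^{i\phi}u,e^{-i\phi}u)$, and this group is irreducible on $\mathbb C^{2m}$. By Schur's lemma, a limit $(Y_1,\dots,Y_l)$ in Proposition 1 satisfies

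$$E\,Y_jY_k^*\in\mathbb C\cdot1,\qquad E\,Y_j(\mathsf JY_k)^*\in\mathbb C\cdot1.\tag{5}$$

These matrices determine its covariance.

We define $\Omega_n$ as the set of graphs in $\mathcal T_n$, with spin rotations, for which the conditional probability of $\mathcal G_n^c$ is at most $P(\mathcal G_n^c)^{1/2}$. Markov's inequality gives $P(\Omega_n)\to1$. In Sections III and IV a sequence from $\Omega_n$ is fixed.

We also need a sampling estimate. Jointly Gaussian real variables satisfy $|\operatorname{Cov}(e^{iA},e^{iA'})|\le|\operatorname{Cov}(A,A')|$. Consider a Gaussian vector in $\mathcal V^l$ with any mean and covariance $C$. Let $\varphi$ be the empirical characteristic function of its vertex or half-bond values, at a fixed argument. The Cauchy–Schwarz inequality gives

$$\operatorname{Var}\varphi=O(\|C\|_{\rm HS}/n).\tag{6}$$

## III. Non-trivial Topology: Intermediate Time-Case

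Let $\operatorname{tr}$ denote the normalized trace on $2m\times2m$ matrices. Put

$$G=(1-zU)^{-1},\qquad F=2G-1,\qquad z=e^{2iw/N},$$

and let $F_e$ be the block of $F$ on the bond $e$. The levels are the poles of

$$s_n(w)=\frac{i}{\kappa N}\operatorname{Tr}F=\frac1N\sum_{k=1}^N\cot\frac{x_k-w}N .$$

Write $\partial_e=\partial/\partial\phi_e$. From $\partial_eU=iP_eU$ we get $\partial_eG=iGP_e(G-1)$, and therefore

$$\partial_eF_e=\tfrac i2(F_e^2-1),\qquad \partial_e\operatorname{Tr}F=iz\,\partial_z\operatorname{Tr}F_e .\tag{7}$$

For $|z|<1$ we have $\operatorname{Re}F=(1-|z|^2)GG^*>0$. The *return amplitude*

$$f_e=(F_e-1)(F_e+1)^{-1}$$

is thus holomorphic in $z$ and has norm less than one. It satisfies

$$\partial_ef_e=if_e,\qquad 1-f_ef_e^*=(1-f_e)(\operatorname{Re}F_e)(1-f_e^*).\tag{8}$$

Since $F_e=1+2\sum_{j\ge1}f_e^j$, the average of $F_e$ over $\phi_e$ alone equals $1$.

A common shift of all phases translates the levels and preserves the eigenprojections. We refer to this as *stationarity*.

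By *scale $R$* we mean $w=iR$, so that $z=r=e^{-2R/N}$. This scale probes times of order $N/R$.

**Lemma 2.** *All moments of $s_n(w)$ are bounded in $n$, locally uniformly for non-real $w$. Let $\Phi_e$ be any of $\operatorname{tr}f_e$, $\operatorname{tr}f_e^2$ and $\operatorname{tr}f_e^2f_e^*$. At scales $R\le N$,*

$$\mathbb E|s_n(iR)-i|^2\le C/R,\qquad \mathbb E|\langle\Phi_e\rangle|^2\le C/R .$$

*Proof.* For the moments we adapt an argument of Combes, Germinet and Klein [19]. Let

$$p=\operatorname{Im}s_n(iR)=\langle\operatorname{tr}\operatorname{Re}F_e\rangle,$$

and let $p^{(e)}$ be its value at $\phi_e=0$. Changing one phase changes $G$ by a matrix of rank at most $2m$ and norm at most $2/(1-r)$. Thus $|p-p^{(e)}|\le c:=C/R$. Averaging first over $\phi_e$ gives

$$\mathbb Ep^{j+1}\le\big\langle\mathbb E\,(\operatorname{tr}\operatorname{Re}F_e)(p^{(e)}+c)^j\big\rangle=\big\langle\mathbb E(p^{(e)}+c)^j\big\rangle\le\mathbb E(p+2c)^j .$$

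All moments of $p$ are therefore bounded, and $\operatorname{Var}p\le2c$ because $\mathbb Ep=1$. By stationarity we may also average over $\arg z$. The theorem of M. Riesz on conjugate functions then bounds the moments of $\operatorname{Re}s_n$, and Parseval's identity gives $\mathbb E|s_n(iR)-i|^2=2\operatorname{Var}p$.

For the last estimate, let $e\ne e'$. Then

$$\partial_ef_{e'}=i(1-f_{e'})\,G_{e'e}G_{ee'}\,(1-f_{e'}).$$

Using $GG^*=G^*G=\operatorname{Re}F/(1-r^2)$ and (8), we find

$$\sum_e\|(1-f_{e'})G_{e'e}\|_{\rm HS}^2=\frac{\operatorname{Tr}(1-f_{e'}f_{e'}^*)}{1-r^2}\le\frac{2m}{1-r^2}.$$

The same bound holds for $G_{ee'}(1-f_{e'})$. Hence $\sum_e|\partial_e\Phi_{e'}|\le CN/R$, including the term $e=e'$.

By (8), $\partial_e\Phi_e=ij\Phi_e$ with $j=1$ or $2$. Integration by parts in $\phi_e$ gives $|\mathbb E\,\Phi_e\overline{\Phi_{e'}}|\le\mathbb E|\partial_e\Phi_{e'}|$. Averaging over $e$ and $e'$ completes the proof. ∎

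Next we show that returns remain improbable at all times short of the Heisenberg time.

**Proposition 3.** *Let $\Lambda(R)=\langle\operatorname{tr}f_ef_e^*\rangle$ at scale $R$. Then*

$$\lim_{R\to\infty}\limsup_{n\to\infty}\mathbb E\Lambda(R)=0.$$

*Proof.* Call a scale $R$ *$\eta$-good* if $1/\eta\le R\le\eta N$, $\operatorname{Im}s_n(iR)\le2$, and the three averages $|\langle\Phi_e\rangle|$ are at most $\eta$.

*Step 1: a dichotomy.* We claim that for every $\delta>0$ there is $\eta>0$ such that, on $\mathcal G_n$, no $\eta$-good scale has $\delta<\Lambda<1-\delta$. It suffices to prove $\Lambda(1-\Lambda)\to0$ along a subsequence of any sequence of good scales with $\eta\to0$.

Let $\xi$ be a centred Gaussian vector in $\mathcal V$ with covariance

$$C_r=\operatorname{Re}F=(1-r^2)|1-rU|^{-2}.$$

We have $\operatorname{Tr}C_r=O(n)$ and $\|C_r\|=O(N/R)$, so $\|C_r\|_{\rm HS}=o(n)$. Since $|1-rU|^2=r|1-U|^2+(1-r)^2$,

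$$|1-U|^2C_r\le(1-r^2)/r .\tag{9}$$

The right side tends to zero, so typical realizations of $\xi$ are quasimodes.

Pass to a subsequence along which the empirical law of the real covariance matrices of $B_h\xi$ converges to a law $\nu$. By (6), the empirical law of $B_h\xi$ converges in probability to the corresponding mixture of centred Gaussians. By Proposition 1 this mixture is an invariant Gaussian, with some covariance $A_0$. Thus

$$\int e^{-y\cdot Ay/2}\,\nu(dA)=e^{-y\cdot A_0y/2}\qquad(y\in\mathcal Y).$$

Comparing $y$ with $\sqrt2\,y$ shows that the integrand has variance zero. So $\nu$ is concentrated at $A_0$.

The Hermitian covariance of $B_h\xi$ is $\kappa B_hC_rB_h^*$. By (5), the matrices $B_hC_rB_h^*$ converge in empirical probability to a scalar $\lambda\ge0$. By (4) and (9) so do the matrices $\hat B_hC_r\hat B_h^*$, which represent $\operatorname{Re}F_e$. Since $\|f_e\|\le1$, equation (8) yields

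$$\big\langle\|1-f_ef_e^*-\lambda(1-f_e)(1-f_e^*)\|\big\rangle\to0 .$$

Take the averaged trace of the matrix inside the norm, first as it stands and then after multiplication by $f_e$. All terms $\langle\Phi_e\rangle$ tend to zero, leaving

$$1-\Lambda=\lambda(1+\Lambda)+o(1),\qquad \lambda\Lambda=o(1).$$

Hence $\Lambda(1-\Lambda)\to0$.

*Step 2: descent through the scales.* The pseudo-hyperbolic distance between $r$ and $r^2$ is $r/(1+r+r^2)\le1/3$. The Schwarz–Pick lemma, applied to matrix elements between unit vectors, gives $\|f_e(r)\|\le\|f_e(r^2)\|+1/3$. Therefore

$$\Lambda(R)^{1/2}\le\big(2m\Lambda(2R)\big)^{1/2}+\tfrac13 .\tag{10}$$

Take $\delta$ so small that $(\sqrt{2m\delta}+\frac13)^2<1-\delta$, and take $\eta$ from Step 1. For $R\ge1/\eta$, consider all scales $2^jR\le\eta N$ with $j\ge0$. By Lemma 2 they are all good, except with probability at most $C\eta^{-2}\sum_j(2^jR)^{-1}$.

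At the largest of these scales $r\le e^{-\eta}$, so (2) gives $\Lambda=o(1)$. On $\mathcal G_n$, inequality (10) and Step 1 pass the bound $\Lambda\le\delta$ from each scale to the next smaller one. Consequently

$$\limsup_n\mathbb E\Lambda(R)\le\delta+C\eta^{-2}/R .$$

Let $R\to\infty$ and then $\delta\to0$. ∎

## IV. Non-trivial Topology: Heisenberg Time-Case

Choose unit eigenvectors $\psi_k\in\mathcal V$ such that the spaces $\operatorname{span}(\psi_k,T\psi_k)$ are mutually orthogonal, and let $\Pi_k$ be the projections onto these spaces. In a degenerate eigenspace we use a measurable rule that depends only on that eigenspace. For a uniformly random half-bond $h$, put

$$W_k=N\hat B_h\Pi_k\hat B_h^*,\qquad M_n(w)=i\hat B_hF\hat B_h^*=\frac1N\sum_{k=1}^NW_k\cot\frac{x_k-w}N .$$

We extend $W_k$ periodically along with $x_k$. Note that $\langle\operatorname{tr}W_k\rangle=1$.

**Lemma 4.** *Fix $A>0$. The empirical law of $(W_k)_{|x_k|\le A}$ approaches, in probability, the law of independent copies of*

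$$W=\beta^{-1}\big(YY^*+(\kappa-1)\,\mathsf JY(\mathsf JY)^*\big),$$

*where $Y$ is a standard Gaussian vector in $\mathcal Y$.*

*Proof.* We first exclude loss of mass to a few bonds. Define

$$\varepsilon_n(L)=\mathbb E\Big\langle\sum_{0\le x_k<\pi}\operatorname{tr}W_k\,\mathbf 1\{\operatorname{tr}W_k>L\}\Big\rangle,\qquad 
X=\operatorname{tr}\operatorname{Im}M_n(iR)=\sum_{k\in\mathbb Z}\frac{R\operatorname{tr}W_k}{x_k^2+R^2}.$$

The variable $X$ is nonnegative and has mean one. By Proposition 3 it tends to one in probability, and hence in $L^1$, as $n\to\infty$ and then $R\to\infty$.

A level with $|x_k|\le R$ and $\operatorname{tr}W_k>4R$ forces $X>2$. Stationarity and $\pi^{-1}\int_{-R}^RR\,dx/(x^2+R^2)=\frac12$ therefore give

$$\tfrac12\varepsilon_n(4R)\le\mathbb E\langle X\mathbf 1\{X>2\}\rangle\le2\,\mathbb E\langle|X-1|\rangle .$$

Thus $\lim_{L\to\infty}\limsup_n\varepsilon_n(L)=0$.

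Apply Markov's inequality along a rapidly increasing sequence of values of $L$, together with Lemma 2. Outside events of arbitrarily small probability, $\mathcal G_n$ holds, the number of levels in $[-A,A]$ is bounded, and their variables $\operatorname{tr}W_k$ are uniformly integrable over $h$. Consider any sequence of such configurations with a constant number of levels in $[-A,A]$.

The vectors $\sqrt{\beta N}\,\psi_k$ form a quasimode. Put $Y_k=\sqrt{\beta N}B_h\psi_k$. For an eigenvector $|B_h\psi|=|\hat B_h\psi|$, so $|Y_k|^2=2\beta q\operatorname{tr}W_k$. Second moments therefore pass to the Gaussian limits of Proposition 1. By (3),

$$\langle Y_j^*Y_k\rangle=2\beta q\,\delta_{jk},\qquad \langle(\mathsf JY_j)^*Y_k\rangle=2\beta q\,(T\psi_j)^*\psi_k .$$

The last inner product is zero in the symplectic case and $\delta_{jk}$ in the orthogonal case. By (5), the limiting $Y_k$ are independent standard Gaussians in $\mathcal Y$. Finally, (4) allows $B_h$ to be replaced by $\hat B_h$. ∎

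The spin enters the rest of the proof only through three moments of $W$. If $\mathsf J^2=-1$, then $\mathsf JY$ is orthogonal to $Y$. So in both cases $W$ is a multiple of a projection of rank $\kappa$, which gives $\operatorname{tr}W^2=2q(\operatorname{tr}W)^2$. Moreover, $2\beta q\operatorname{tr}W$ is a $\chi^2$ variable with $2\beta q$ degrees of freedom. Hence

$$EW=1,\qquad \operatorname{Var}(\operatorname{tr}W)=\frac1{\beta q},\qquad E\operatorname{tr}W^2=2q+\frac2\beta .\tag{11}$$

**The limiting resolvent.** The $s_n$ are Nevanlinna functions: they are holomorphic with nonnegative imaginary part on the upper half-plane, and satisfy $s_n(\bar w)=\overline{s_n(w)}$. By Lemma 2 they are tight for locally uniform convergence.

Let $s$ be a limit in law along a subsequence. The levels converge to its poles, again denoted $x_k$. The function $s$ is stationary, has all moments, and satisfies $s(iR)\to i$ in $L^2$. It therefore has no linear term and has infinitely many poles, and

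$$s(w)-s(w')=\sum_k\Big(\frac1{x_k-w}-\frac1{x_k-w'}\Big).$$

Along the same subsequence, $(s_n,M_n)$ converges in law to $(s,M)$, where

$$M(w)=s(w)+\sum_k\frac{W_k-1}{x_k-w}\tag{12}$$

and the $W_k$ are now independent copies of $W$, independent of $s$. To see this, write

$$M_n(w)-s_n(w)=M_n(iR)-s_n(iR)+\sum_{k\in\mathbb Z}(W_k-1)\Big(\frac1{x_k-w}-\frac1{x_k-iR}\Big).$$

For large $R$, the difference $M_n(iR)-s_n(iR)$ is small in probability by Lemma 2 and Proposition 3. The terms with $|x_k|>A$ have total expected norm $O_{R,w}(1/A)$. Lemma 4 applies to the remaining terms. In (12), the sum at $w=iR$ has conditional variance $O(\operatorname{Im}s(iR)/R)$. Letting $n$, $A$ and $R$ tend to infinity in this order proves the assertion. By normality the convergence is locally uniform, so it includes derivatives.

**The loop equations.** For non-real $w_1,\dots,w_p$, write

$$s_j=s(w_j),\qquad S=\prod_{j\ge2}s_j,\qquad S_j=\prod_{i\ge2,\ i\ne j}s_i .$$

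We use the following result.

**Theorem (Bourgade and Huang [13, Theorem 1.5]).** *Let $\beta>0$ be rational. Let $s$ be a random Nevanlinna function with all moments finite, whose representing measure is a locally finite sum of unit point masses. Suppose that for all $p\ge1$ and all non-real $w_1,\dots,w_p$,*

$$E\Big[\Big(s_1^2+1+\Big(\frac2\beta-1\Big)s_1'\Big)S+\frac2\beta\sum_{j=2}^pS_j\,\partial_{w_j}\frac{s_1-s_j}{w_1-w_j}\Big]=0 .\tag{13}$$

*Then the poles of $s$ form the $\mathrm{Sine}_\beta$ process of density $1/\pi$.*

To verify (13), let $\chi$ be a continuous function of $\|f_e\|$ at scale $1$, with compact support in $[0,1)$. By (8), $\chi$ does not depend on $\phi_e$. Therefore

$$\mathbb E\Big\langle\chi\,\partial_e\Big(\operatorname{tr}M_n(w_1)\prod_{j\ge2}s_n(w_j)\Big)\Big\rangle=0 .$$

Equation (7) becomes

$$\partial_e\operatorname{tr}M_n=\tfrac12(\operatorname{tr}M_n^2+1),\qquad \partial_es_n=q\operatorname{tr}M_n' .$$

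On the support of $\chi$, the matrix $M_n(i)$ is bounded. By the Nevanlinna representation, so are $M_n$ and $M_n'$ at each $w_j$. Lemma 2 then gives uniform integrability, and we can let $n\to\infty$.

In the limit, $\operatorname{Im}M(i)=\sum_kW_k/(x_k^2+1)$ is almost surely positive definite, since there are infinitely many independent terms and $EW=1$. Thus the limiting return amplitude has norm less than one, and we can let $\chi$ increase to $1$. Dominated convergence applies because (12) has all moments. We obtain

$$E\Big[\tfrac12\big(\operatorname{tr}M(w_1)^2+1\big)S+q\sum_{j\ge2}S_j\operatorname{tr}M(w_1)\operatorname{tr}M'(w_j)\Big]=0 .\tag{14}$$

By (11) and (12),

$$E\big[\operatorname{tr}M(w_1)^2\,\big|\,s\big]=s_1^2+\Big(2q+\frac2\beta-1\Big)s_1',$$

$$E\big[\operatorname{tr}M(w_1)\operatorname{tr}M'(w_j)\,\big|\,s\big]=s_1s_j'+\frac1{\beta q}\,\partial_{w_j}\frac{s_1-s_j}{w_1-w_j}.$$

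After substitution in (14), the terms that still contain $q$ add up to

$$q\,E\Big[s_1'S+\sum_{j\ge2}s_1s_j'S_j\Big]=q\,\frac d{dx}\,E\prod_{j=1}^ps(w_j+x)\Big|_{x=0}.$$

This vanishes by stationarity. What remains is one half of (13). The size of the spin has dropped out, and only the sign of $J^2$ survives, through $\beta$.

Every subsequential limit of the levels is therefore $\mathrm{Sine}_\beta$. The number of levels in a bounded interval is at most $C\operatorname{Im}s_n(i)$, so Lemma 2 also gives convergence of all correlation measures. This proves (i).

**The form factor.** Expanding $F$ in powers of $U$ and using stationarity gives, for $y>0$,

$$\operatorname{Var}\operatorname{Im}s_n(iy)=\frac2N\sum_{t\ge1}e^{-4yt/N}K_n(t).$$

By Lemma 2 and (i), the left side converges to the variance of $\sum_ky/(x_k^2+y^2)$ under $\mathrm{Sine}_\beta$. By the definition of $K_\beta$, that variance is $2\int_0^\infty e^{-4y\tau}K_\beta(\tau)\,d\tau$. The continuity theorem for Laplace transforms proves (ii).

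**The spectrum of a single graph.** As in [20], the Kronecker–Weyl theorem makes the phases $k\ell_e$ independent and uniform when $k_{\max}\to\infty$. The differences $k_j-k$ become the zeros $y_j$ of $\det(1-e^{iy\mathsf L}U)$, where $\mathsf L$ is the diagonal operator of bond lengths.

Write the eigenvalues of $e^{iy\mathsf L}U$ as $e^{-i\theta_j(y)}$, with analytic branches. The velocities $v_j=-\theta_j'$ are expectation values of $\mathsf L$ in eigenvectors, so they lie in $[\ell_-,\ell_+]$. Each lifted branch thus has exactly one zero $y_j$, and

$$\theta_j(0)-\bar\ell y_j=\int_0^{y_j}(v_j-\bar\ell)\,dy .\tag{15}$$

We claim that $N^{-1}\sum_{j=1}^N|v_j-\bar\ell|^2\to0$, uniformly in the phases. This is quantum ergodicity, and the argument follows Brammall and Winn [21]. Let $\mathsf L_0=\mathsf L-\bar\ell$, with vector of entries $g=(g_h)$. For every $t_0$, the quantity in question is at most

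$$\frac1{mdn}\Big\|\frac1{t_0}\sum_{t=1}^{t_0}U^{-t}\mathsf L_0U^t\Big\|_{\rm HS}^2=\frac1{t_0^2}\sum_{t,t'=1}^{t_0}\frac{g\cdot\mathcal M^{|t-t'|}g}{dn}+o(1).$$

Here $\mathcal M$ is the doubly stochastic classical evolution on half-bonds, with transition probabilities $|\sigma_{ij}|^2$. We have used that walks without backtracking on a tree are determined by their ends.

Any two half-bonds at a vertex have a common successor under $\mathcal M$, and adjacent vertices are joined by a transition. The adjacency gap therefore gives $g\cdot(1-\mathcal M)g\ge c\|g\|^2$ for all $g$ of mean zero. On such vectors $1-\mathcal M$ has a bounded inverse, so the partial sums of $\mathcal M^t$ are bounded. The last display is thus $O(1/t_0)+o(1)$, which proves the claim.

For each $y$, the operator $e^{iy\mathsf L}U$ has the law of $U$. Sum the modulus of (15) over the branches with $|y_j|\le A/N$. By stationarity and the claim, the expectation of this sum is at most

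$$\int_{-A/N}^{A/N}\mathbb E\sum_j|v_j-\bar\ell|\,\mathbf 1\{|\theta_j(y)|\le A\ell_+/N\}\,dy=o(1/N).$$

The points $\frac12N\bar\ell y_j$ therefore have the same limit as $x_j=\frac12N\theta_j(0)$. This proves (iii). ∎

**Conclusion.** The complete orbit-pair sum (1) converges to the random matrix form factor on every window of $\tau$. In the symplectic case, for $0<\delta<1$,

$$\lim_{n\to\infty}\frac1{2\delta N}\sum_{|t-N|\le\delta N}K_n(t)=\frac14\ln\frac1\delta+\frac34 .$$

For the same typical graphs without spin, this limit stays bounded and tends to $2-\ln3$ as $\delta\to0$. The singularity is thus caused by the spin, as proposed in [2].

The proof gives no rate of convergence and no limit for $K_n(t)$ at a single time. It does not cover vertices with back-scattering or Hamiltonian flows.

## V. Appendix

We prove Proposition 1. The star–bond entropy inequality and its analysis by heat flow go back to [16]. Smoothing by a Gaussian field whose covariance is a Poisson kernel of the operator is used in [14, 15]. Here the spin rotations and phases must be averaged as well, and this produces the invariance of the limit.

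Fix $l$, and let $\mathcal V$ and $\mathcal Y$ now denote the $l$-fold spaces. Write $\mathcal V=\mathcal X^n$, with one factor per vertex. These spaces and the maps $B_h$ do not depend on the configuration, and

$$D:=\dim\mathcal V=n\dim\mathcal X=\tfrac{dn}2\dim\mathcal Y .$$

For a law $\mu$ on $\mathcal X$, let $\rho=d^{-1}\sum_hB_h\mu$, where the sum is over the half-bonds of one vertex. Let $\mu_t$ and $\rho_t$ be the convolutions of $\mu$ and $\rho$ with $N(0,t\cdot1)$. We identify these with their densities and write $H$ for differential entropy.

Call $\mu$ *attainable* if, along a subsequence, there are $C$ and $\epsilon_n\to0$ such that the following event has probability at least $1/n$. The graph is in $\mathcal T_n$, and there is $\Psi$ with

$$\|\Psi\|^2\le Cn,\qquad \|(1-U)\Psi\|^2\le\epsilon_nn,$$

whose empirical vertex law is within $\epsilon_n$ of $\mu$ in the bounded Lipschitz metric.

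It suffices to show that $\rho$ is a centred invariant Gaussian whenever $\mu$ is attainable. Indeed, fix $C$ and $\delta$. The laws with second moment at most $C$ whose $\rho$ has distance at least $\delta$ from these Gaussians form a compact set. If none is attainable, each has a neighbourhood and a tolerance $\epsilon$ for which the corresponding probability tends to zero. A finite cover, followed by a diagonal choice over $l$, $C$ and $1/\delta$, gives the events $\mathcal G_n$.

Let $\mu$ be attainable. It has a finite second moment.

*Step 1: truncation.* Set $\Psi$ to zero at the vertices where its norm exceeds $L$. By (4), this increases $\|(1-U)\Psi\|^2$ by at most

$$dnL^2\big(\mu(|x|\ge L)+o(1)\big).$$

Since $L^2\mu(|x|\ge L)\to0$, we can let $L\to\infty$ slowly. We may therefore assume that the empirical law of $\Psi$ converges to $\mu$ together with its second moment, that is, in the Wasserstein distance $W_2$.

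*Step 2: a lower bound.* Fix $t>0$ and $0<r<1$. Let $\xi$ be centred Gaussian with covariance $tC_r$. Since $C_r=\sum_{j\in\mathbb Z}r^{|j|}U^j$, property (2) shows that the vertex blocks of $C_r$ tend to $1$ at all but $o(n)$ vertices. Expanding $\ln(1-rU)$ and using (2) again gives

$$\ln\det{}_{\mathcal V}C_r=D\ln(1-r^2)+o(n).$$

By (6), the empirical law of $\Psi+\xi$ converges in probability to $\mu_t$. Its second moment converges too, since $\|C_r\|$ is bounded. Let $\mathcal A_n\subset\mathcal V$ be the deterministic set of vectors whose empirical law lies within $W_2$-distance $\epsilon_n'$ of $\mu_t$. If $\epsilon_n'\to0$ slowly enough, then $\Psi+\xi\in\mathcal A_n$ with probability tending to one.

Put $\epsilon^2=t(1-r^2)/r$, and let $\Theta_\epsilon$ be the density of $N(0,\epsilon^2\cdot1)$ on $\mathcal Y$. Using (4), define

$$I=\int_{\mathcal A_n}\frac{e^{-\|(1-U)X\|^2/2\epsilon^2}}{(2\pi\epsilon^2)^{D/2}}\,dX=\int_{\mathcal A_n}\prod_e\Theta_\epsilon(B_hX-O_hB_{\bar h}X)\,dX .$$

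For $X=\Psi+\xi\in\mathcal A_n$ we have $\|(1-U)X\|^2=\|(1-U)\xi\|^2+o(n)$. By (9), $\epsilon^{-2}|1-U|^2\le(tC_r)^{-1}$. The integrand is therefore at least $r^{D/2}e^{-o(n)}$ times the density of $\Psi+\xi$. This holds on an event of probability at least $1/n$, so the average of $I$ over all configurations satisfies

$$EI\ge r^{D/2}e^{-o(n)} .\tag{16}$$

*Step 3: an upper bound.* The function $\ln\mu_t$ is continuous with at most quadratic growth. Hence $\prod_v\mu_t(X_v)=e^{-nH(\mu_t)+o(n)}$ on $\mathcal A_n$, and

$$\operatorname{vol}\mathcal A_n\le e^{nH(\mu_t)+o(n)}.\tag{17}$$

Our graph is a uniform pairing of the half-bonds conditioned on simplicity, an event whose probability is bounded below [18]. For an upper bound we may thus average over all pairings. Averaging one factor of $I$ over its phase and spin rotation gives the bounded continuous kernel

$$\mathsf k(y,y')=\int\Theta_\epsilon(y-O_{\phi,u}y')\,\frac{d\phi}{2\pi}\,du .$$

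Fix $X\in\mathcal A_n$, put $y_h=B_hX$, and let $\alpha=(\rho_t+\delta)^{-1/2}$ with $\delta>0$. Partition $\mathcal Y$ into $j_0$ cells with null boundaries, and let $\nu_c$ be the fraction of the $y_h$ in the cell $c$.

A uniform pairing is obtained by ordering the half-bonds at random and pairing consecutive ones. The resulting sequence of cells is an independent sample from $\nu$, conditioned to have frequencies exactly $\nu$. That condition has probability at least $(dn+1)^{-j_0}$. Thus

$$E\prod_e\mathsf k(y_h,y_{\bar h})\alpha(y_h)\alpha(y_{\bar h})\le(dn+1)^{j_0}\Big(\sum_{c,c'}\nu_c\nu_{c'}\sup_{y\in c,\,y'\in c'}\mathsf k(y,y')\alpha(y)\alpha(y')\Big)^{dn/2}.$$

Let $n\to\infty$ and then refine the partition. Since $\alpha\rho_t\le\sqrt{\rho_t}$, the limit of the bracket is at most

$$Z_\epsilon=\iint\mathsf k(y,y')\sqrt{\rho_t(y)\rho_t(y')}\,dy\,dy' .$$

Also,

$$\prod_h\alpha(y_h)^{-1}=\exp\Big(\frac{dn}2\int\rho_t\ln(\rho_t+\delta)+o(n)\Big),$$

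and the integral tends to $-H(\rho_t)$ as $\delta\to0$. These estimates are uniform over $\mathcal A_n$. Combining them with (16) and (17) gives

$$\tfrac12\dim\mathcal X\,\ln r\le H(\mu_t)-\tfrac d2H(\rho_t)+\tfrac d2\ln Z_\epsilon .$$

Now let $r\to1$, so that $\epsilon\to0$. Since $\Theta_\epsilon$ is an approximate identity in $L^2$,

$$H(\mu_t)\ge\tfrac d2H(\rho_t)-\tfrac d2\ln Z,\qquad Z=\iint\sqrt{\rho_t(y)\rho_t(O_{\phi,u}y)}\,dy\,\frac{d\phi}{2\pi}\,du .\tag{18}$$

Here $Z\le1$, with equality only if $\rho_t$ is invariant under all $O_{\phi,u}$.

*Step 4: the reverse inequality.* We use the heat-flow proof of the entropic Brascamp–Lieb inequality [22]. Put

$$\Delta(t)=\tfrac12\sum_hH(B_h\mu_t)-H(\mu_t).$$

Let $x$ have law $\mu_t$, and let $\zeta=\nabla\ln\mu_t(x)$. The corresponding score of $B_h\mu_t$ is $E[B_h\zeta\,|\,B_hx]$. De Bruijn's identity and (3) give

$$\Delta'(t)=-\tfrac14\sum_hE\big|B_h\zeta-E[B_h\zeta\,|\,B_hx]\big|^2\le0 .$$

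Moreover $\Delta(t)\to0$ as $t\to\infty$, because $\dim\mathcal X=\frac d2\dim\mathcal Y$. Hence $\Delta\ge0$.

On the other hand, (18) and the concavity of $H$ give $\Delta\le\frac d2\ln Z\le0$. Equality therefore holds throughout, for every $t$. It follows that:

- $\rho_t$ is invariant under all $O_{\phi,u}$;
- every $B_h\mu_t$ equals $\rho_t$, by strict concavity;
- $B_h\nabla\ln\mu_t(x)$ depends only on $B_hx$.

*Step 5: equality forces a Gaussian.* Let $Q_h=B_h^*B_h$, an orthogonal projection of $\mathcal X$. Let $\mathsf t$ be the third derivative of $\ln\mu_t$ at any point. The last property in Step 4 gives $\mathsf t(Q_hx,x',(1-Q_h)x'')=0$ for all $x,x',x''$.

By symmetry of $\mathsf t$, each $Q_h$ can then be moved from one argument to another. Consequently

$$\mathsf t(Q_hQ_{h'}x,x',x'')=\mathsf t(x,Q_{h'}x',Q_hx'')=\mathsf t(Q_{h'}Q_hx,x',x'').$$

The space $\mathcal N=\{x:\mathsf t(x,\cdot,\cdot)=0\}$ is thus invariant under the $Q_h$ and contains the ranges of their commutators. So the $Q_h$ commute on $\mathcal N^\perp$.

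Suppose $\mathcal N^\perp\ne0$. Then the $Q_h$ have a common eigenvector $a\ne0$. Since $\sum_hQ_h=2$ and $d\ge3$, there are indices $i\ne j$ with $Q_ia=a$ and $Q_ja=0$. The first condition means

$$a=\mathbf e_i\otimes c+\sigma^*\mathbf e_i\otimes c'$$

for some spinor tuples $c$ and $c'$, where $\mathbf e_i$ is a basis vector of $\mathbb C^d$. The second condition then reads $\overline{\sigma_{ij}}\,c'=0$ and $\sigma_{ji}\,c=0$. The off-diagonal entries of $\sigma$ are nonzero, so $a=0$, a contradiction.

Hence $\mathsf t=0$ everywhere, and $\mu_t$ is Gaussian. So is $\rho_t=B_h\mu_t$, which is centred because it is invariant and $O_{\phi+\pi,u}=-O_{\phi,u}$. Letting $t\to0$ shows that $\rho$ is a centred invariant Gaussian. This proves Proposition 1. ∎

## References

[1] O. Bohigas, M.-J. Giannoni and C. Schmit, Phys. Rev. Lett. **52** (1984) 1.

[2] S. Heusler, J. Phys. A **34** (2001) L483.

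[3] M. Sieber and K. Richter, Phys. Scr. **T90** (2001) 128.

[4] J. Bolte and S. Keppeler, J. Phys. A **32** (1999) 8863.

[5] J. Bolte and J. Harrison, *The spin contribution to the form factor of quantum graphs*, arXiv:nlin/0304046.

[6] S. Müller, S. Heusler, P. Braun, F. Haake and A. Altland, Phys. Rev. E **72** (2005) 046207.

[7] P. Braun, *Beyond the Heisenberg time: Semiclassical treatment of spectral correlations in chaotic systems with spin 1/2*, arXiv:1110.4567.

[8] T. Kottos and U. Smilansky, Ann. Phys. **274** (1999) 76.

[9] S. Gnutzmann and A. Altland, Phys. Rev. E **72** (2005) 056215; Z. Pluhař and H. A. Weidenmüller, *Universal quantum graphs*, arXiv:1312.2349.

[10] A. Maltsev and M. Osman, *Mesoscopic linear statistics for two ensembles of quantum graphs*, arXiv:2607.02356.

[11] M. L. Mehta, *Random Matrices*, 3rd ed., Elsevier (2004).

[12] J. M. Harrison, U. Smilansky and B. Winn, *Quantum graphs where back-scattering is prohibited*, arXiv:0708.0839.

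[13] P. Bourgade and J. Huang, *Loop equations characterize random matrix statistics*, arXiv:2607.07617.

[14] Y. He, J. Huang and X. Wang, *Bulk universality of random regular graphs*, arXiv:2610.08127.

[15] OpenAI, *GOE bulk universality for fixed-degree random regular graphs*, preprint (2026), github.com/openai/math.

[16] Á. Backhausz and B. Szegedy, Ann. Probab. **47** (2019) 1677.

[17] J. Huang and H.-T. Yau, *Spectrum of random d-regular graphs up to the edge*, arXiv:2102.00963.

[18] B. Bollobás, European J. Combin. **1** (1980) 311; J. Friedman, Mem. Amer. Math. Soc. **195** (2008), no. 910.

[19] J.-M. Combes, F. Germinet and A. Klein, J. Stat. Phys. **135** (2009) 201.

[20] F. Barra and P. Gaspard, J. Stat. Phys. **101** (2000) 283; G. Berkolaiko and B. Winn, *Relationship between scattering matrix and spectrum of quantum graphs*, arXiv:0801.4104.

[21] M. Brammall and B. Winn, *Quantum ergodicity for quantum graphs without back-scattering*, arXiv:1507.06520.

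[22] E. Carlen and D. Cordero-Erausquin, Geom. Funct. Anal. **19** (2009) 373.
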